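\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{idea}{Idea of the proof}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Id}{Id}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HFKh}{\widehat{\mathit{HFK}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\td}{\widetilde}
\newcommand{\bolda}{\boldsymbol{\alpha}}
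\newcommand{\boldb}{\boldsymbol{\beta}}
\newcommand{\boldd}{\boldsymbol{\delta}}

\begin{document}

\title{Rigidity of concordance maps in knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10; 57K18}
\keywords{Ribbon concordance; Knot Floer homology; Genus}

\begin{abstract}
A ribbon or invertible concordance~$\CC$ from~$K_0$ to~$K_1$ induces an
injection~$F_\CC$ on knot Floer homology. We study when this injection is
proper. Call a knot~$K$ of genus~$g$ \emph{sharp} if $\dim \HFKh(K,g)$ is the
absolute value of the coefficient of~$t^g$ in its Alexander polynomial. Fibred,
alternating, quasi-alternating, and positive knots are sharp. We show that
if~$K_1$ is sharp and~$F_\CC$ is non-zero in Alexander grading~$g(K_1)$, then
$K_0 = K_1$. Hence, if either knot is sharp, $F_\CC$ is an isomorphism only when
the two knots are isotopic.

It follows that positive knots are minimal under ribbon concordance, as
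conjectured by Boninger and Greene. Furthermore, a strictly descending chain of
ribbon concordances starting at an alternating or quasi-alternating knot~$K$ has
length at most~$g(K)$. This answers a question of Gordon for these knots.
\end{abstract}

\maketitle

% ----------------------------------------------------------------
\section{Introduction}

Knot Floer homology, due to Ozsv\'ath and Szab\'o~\cite{OSknots} and to
Rasmussen~\cite{Ras}, assigns to an oriented knot~$K$ in~$S^3$ a finite
dimensional vector space
\[
\HFKh(K) = \bigoplus_{i,j \in \Z} \HFKh_j(K,i)
\]
over~$\FF_2$. If $\Delta_K(t) = \sum_i a_i(K)t^i$ is the symmetrized Alexander
polynomial, then $\HFKh(K,i)$ has Euler characteristic~$a_i(K)$. The largest~$i$
for which this group is non-zero is the Seifert genus~$g(K)$; see~\cite{OSgenus}.
We are interested in how these groups behave under two kinds of concordance.

\begin{defn}
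A \emph{concordance}~$\CC$ from~$K_0$ to~$K_1$ is a smooth annulus connecting
the two knots in an integer homology cobordism from~$S^3$ to~$S^3$. Let~$M_i$ be
the exterior of~$K_i$, and~$W$ the exterior of the annulus.
\begin{enumerate}
\item We call~$\CC$ \emph{ribbon} if~$W$ can be built from $M_0 \times I$ using
only 1-handles and 2-handles.
\item We call~$\CC$ \emph{invertible} if composing it with some concordance
from~$K_1$ to~$K_0$ gives the product $(S^3 \times I, K_0 \times I)$.
\end{enumerate}
\end{defn}

The first class contains the ribbon concordances of Gordon~\cite{Gordon}, which
are the annuli in $S^3 \times I$ without local maxima, and also the strongly
homotopy-ribbon concordances of~\cite{MZ}.

Juh\'asz and Marengon~\cite[Theorem~1.2]{JM} showed that the map
\[
F_\CC \colon \HFKh(K_0) \to \HFKh(K_1)
\]
of a concordance, decorated by two arcs, preserves both gradings and is
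non-zero. They also proved that it is injective if~$\CC$ is invertible.
Zemke~\cite{Zemke} established injectivity for Gordon's ribbon concordances.
His result was extended to the generality above by Miller and Zemke~\cite{MZ}
and by Daemi, Lidman, Vela-Vick, and Wong~\cite{DLVW}. So, for both kinds of
concordance,
\begin{equation} \label{eqn:weak}
\dim \HFKh_j(K_0,i) \le \dim \HFKh_j(K_1,i) \quad \text{and} \quad g(K_0) \le g(K_1).
\end{equation}
These results do not say when equality holds. We settle this for the following
class of knots.

\begin{defn}
A knot~$K$ of genus~$g$ is \emph{sharp} if $\dim \HFKh(K,g) = |a_g(K)|$. It is
\emph{totally sharp} if $\dim \HFKh(K,i) = |a_i(K)|$ for every~$i \in \Z$.
\end{defn}

Equivalently, $K$ is sharp if $\HFKh(K,g)$ is supported in Maslov gradings of a
single parity. Alternating and quasi-alternating knots are totally sharp, while
fibred knots and homogeneous knots, such as positive knots, are sharp
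(Lemma~\ref{lem:examples}). Our main result says that non-vanishing of~$F_\CC$
in one grading then determines the knot. We write $K_0 = K_1$ if the two oriented
knots are isotopic.

\begin{thm} \label{thm:main}
Let~$\CC$ be a decorated concordance from~$K_0$ to~$K_1$ that is ribbon or
invertible. Suppose that~$K_1$ is sharp, and let $g = g(K_1)$. Then the following
are equivalent:
\begin{enumerate}
\item \label{it:nonzero} $F_\CC \colon \HFKh(K_0,g) \to \HFKh(K_1,g)$ is non-zero,
\item \label{it:genus} $g(K_0) = g(K_1)$,
\item \label{it:equal} $K_0 = K_1$,
\item \label{it:iso} $F_\CC \colon \HFKh(K_0) \to \HFKh(K_1)$ is an isomorphism.
\end{enumerate}
\end{thm}

To make the rank inequality in~\eqref{eqn:weak} strict, sharpness of either end
suffices.

\begin{cor} \label{cor:strict}
Suppose that there is a ribbon or invertible concordance from~$K_0$ to
$K_1 \neq K_0$, and that at least one of the two knots is sharp. Then
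\[
\dim \HFKh(K_0,g(K_1)) < \dim \HFKh(K_1,g(K_1)).
\]
\end{cor}

\begin{proof}
Otherwise, $F_\CC$ is a graded isomorphism between these two groups. So the knots
have the same genus and both are sharp, contradicting Theorem~\ref{thm:main}.
\end{proof}

Write $K_0 \le K_1$ if there is a ribbon concordance from~$K_0$ to~$K_1$ in
Gordon's sense. Agol~\cite{Agol} proved that this is a partial order.
Gordon~\cite[Question~6.2]{Gordon} asked whether every descending sequence is
eventually constant. This is known for sequences containing a fibred knot. In
fact, such a knot has only finitely many predecessors, by work of Baldwin,
Hanselman, and Sivek~\cite{BS, BHS} and of Agol and Ren~\cite{AR}. To our
knowledge, the question was open for alternating knots.

\begin{cor} \label{cor:chain}
Let~$K$ be totally sharp; for example, alternating or quasi-alternating. If
$K = J_0 \ge J_1 \ge \dots \ge J_m$ and consecutive knots are distinct, then
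$m \le g(K)$.
\end{cor}

\begin{proof}
Each $\HFKh(J_k)$ is a bigraded subspace of $\HFKh(K)$, so each~$J_k$ is totally
sharp. By Theorem~\ref{thm:main}, the genus drops at every step.
\end{proof}

Boninger and Greene~\cite{BG} conjectured that positive knots are minimal with
respect to~$\le$. Partial results were obtained in~\cite{BG} and by
Boninger~\cite{Boninger}. We obtain the full conjecture.

\begin{cor} \label{cor:positive}
If~$K$ is sharp and $|\tau(K)| = g(K)$, then $J \le K$ implies $J = K$. In
particular, every positive knot is minimal.
\end{cor}

\begin{proof}
By~\cite{OStau}, we have $g(J) \ge |\tau(J)| = |\tau(K)| = g(K)$, so
Theorem~\ref{thm:main} applies. Positive knots satisfy $\tau = g$ by
Livingston~\cite{Livingston}.
\end{proof}

The closest earlier result is a lemma of Gordon~\cite[Lemma~3.4]{Gordon}: If
$K_0 \le K_1$, the two Alexander polynomials have the same degree, and the
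commutator subgroup of $\pi_1(M_1)$ is transfinitely nilpotent, then $K_0 = K_1$.
The last hypothesis is known for fibred knots, for two-bridge
knots~\cite{Johnson}, and for pseudo-alternating knots such that~$|a_g|$ is a
prime power~\cite{MM}. On the Floer side, equality of ranks has been analysed by
Wang~\cite{Wang} for a single band, and by Hom and Lidman~\cite{HL} for a single
pair of handles attached to a closed 3-manifold. We place no restriction on the
number of handles. The next example shows that Theorem~\ref{thm:main} cannot be
reduced to Gordon's lemma, and that it needs some hypothesis on~$K_1$.

\begin{ex}
The positively clasped 2-twisted Whitehead double of the right-handed trefoil has
$\dim \HFKh(K,1) = |a_1(K)| = 2$ by~\cite{Hedden}, so it is sharp. Its commutator
subgroup contains the trefoil group, hence is not transfinitely nilpotent.

If~$J$ is a non-trivial ribbon knot, then there is a ribbon concordance from the
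2-twisted double of the unknot to that of~$J$. These are distinct genus one knots
with $a_1 \neq 0$. So sharpness cannot be weakened to $a_g \neq 0$ in the
implication \eqref{it:genus}$\Rightarrow$\eqref{it:equal}.
\end{ex}

We have not been able to remove sharpness from Corollary~\ref{cor:strict}. Doing
so would answer Gordon's question for all knots.

\begin{qn}
Does Corollary~\ref{cor:strict} hold when neither knot is sharp?
\end{qn}

We now describe the proof, together with the layout of the paper.
Section~\ref{sec:cob} collects what we need about cobordism maps in sutured Floer
homology. In Section~\ref{sec:sharp}, we study the part of the infinite cyclic
cover of a sharp knot that lies between two lifts of a Seifert surface. The main
new ingredient is in Section~\ref{sec:local}. There, we lift the concordance to a
large cyclic cover, as in~\cite{BS, BHS}, but then attach only some of the lifted
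handles. This turns equality of the top ranks into a divisibility relation
between graded dimensions (Theorem~\ref{thm:divide}), for arbitrary knots. This
step was suggested by the way one-dimensional quantum cellular automata split
into tensor factors~\cite{GNVW}, though we use no result from that theory. In
Section~\ref{sec:twisted}, we deduce that the concordance kills no rational
homology in the metabelian cover of~$M_1$. We conclude in
Section~\ref{sec:type} by applying a theorem of Stallings, as Gordon did one step
higher in the derived series.

% ----------------------------------------------------------------
\section{Special cobordisms of sutured manifolds} \label{sec:cob}

Every component of every sutured manifold below is balanced, and we omit the
sutures from the notation. Sutured Floer homology is taken over~$\FF_2$ unless we
say otherwise. The symbol~$\doteq$ denotes equality up to a unit.

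\subsection{Cobordism maps and gradings}

A \emph{special cobordism}~$W$ from~$N$ to~$N'$ is one that is a product along
$\partial N$. It is built from $N \times I$ by attaching handles of index 1, 2,
and~3 along the interior of $N \times \{1\}$. Juh\'asz~\cite{cob} associates to it
a map
\[
F_W \colon \SFH(N) \to \SFH(N').
\]
These maps are functorial, and they take disjoint unions to tensor
products~\cite[Theorem~11.12]{cob}.

The relative $\mathrm{Spin}^c$ structures on~$N$ form an affine space
over~$H_1(N)$. So a homomorphism from $H_1(N)$ to an abelian group~$A$ gives a
relative $A$-grading on $\SFH(N)$. We write $P(N) \in \Z[A]$ for the graded
dimension, which is defined up to multiplication by an element of~$A$. A linear
map is \emph{homogeneous} if it shifts the grading by a constant.

\begin{lem} \label{lem:homog}
If~$W$ is a special cobordism from~$N$ to~$N'$, and both ends are graded by means
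of a homomorphism $H_1(W) \to A$, then~$F_W$ is homogeneous.
\end{lem}

\begin{proof}
The map~$F_W$ is a sum of maps $F_{W,\mathfrak{s}}$ from
$\SFH(N,\mathfrak{s}|_N)$ to $\SFH(N',\mathfrak{s}|_{N'})$. Two relative
$\mathrm{Spin}^c$ structures on~$W$ differ by a class in
\[
H^2(W,\partial N \times I) \cong H_2(W, N \cup N');
\]
see~\cite[Lemma~3.7]{cob}. This class is a homology in~$W$ between the difference
of their restrictions to~$N$ and the difference of their restrictions to~$N'$.
Hence all the maps $F_{W,\mathfrak{s}}$ shift the grading by the same amount.
\end{proof}

\subsection{Cutting along Seifert surfaces}

Let~$N$ be the exterior of a null-homologous knot in a closed, connected
3-manifold, with two meridional sutures. Fix a Seifert surface~$S$ of genus~$g$.
We write $\Top(N) \subseteq \SFH(N)$ for the sum of the summands whose
$\mathrm{Spin}^c$ structures are outer with respect to~$S$. This is the knot
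Floer homology in Alexander grading~$g$ or~$-g$, according to convention, and it
depends only on~$g$ and the homology class~$[S]$;
see~\cite[Lemma~3.10 and Theorem~1.5]{decomp}.

A \emph{system} is a finite set~$\cS$ of disjoint, connected Seifert surfaces of
genus~$g$ in the class~$[S]$. Let $N(\cS)$ be the result of decomposing~$N$
along~$\cS$.

\begin{prop} \label{prop:cut}
Given systems $\cS' \subsetneq \cS$, there is an injective map
\[
G \colon \SFH(N(\cS)) \to \SFH(N(\cS'))
\]
with the following properties.
\begin{enumerate}
\item \label{it:image} Its image is $\Top(N)$ if $\cS' = \emptyset$, and it is an
isomorphism otherwise.
\item \label{it:graded} It is homogeneous for the grading by $H_1(N(\cS'))$.
\item \label{it:commute} It commutes with the maps of special cobordisms whose
handles are attached away from~$\cS$.
\end{enumerate}
\end{prop}

\begin{proof}
Give each surface in $\cS \setminus \cS'$ a dividing set consisting of one
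boundary-parallel arc, so that the convex decomposition along it is the sutured
decomposition. Let~$G$ be the resulting gluing map of Honda, Kazez, and
Mati\'c~\cite[Theorem~1.3]{TQFT}. For boundary-parallel dividing sets, the gluing
map is the inclusion of a direct summand; see~\cite[Section~6]{contact}
and~\cite[Section~6]{TQFT}.

By~\cite[Section~9]{cob}, it sends the summand of a $\mathrm{Spin}^c$ structure
to the summand of its extension by the contact planes, and extension is affine
over the map induced by inclusion on~$H_1$. This gives~\eqref{it:graded}. When
$\cS' = \emptyset$, these extensions are outer. By~\cite[Theorem~1.3]{decomp}, we
have $\dim \SFH(N(\cS)) = \dim \Top(N)$ for every non-empty system~$\cS$,
so~\eqref{it:image} follows by counting dimensions. Finally, the two compositions
in~\eqref{it:commute} are induced by equivalent sutured cobordisms, and hence
agree by~\cite[Theorem~11.12]{cob}.
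\end{proof}

\subsection{Doubles}

Ni~\cite{Ni} defined endomorphisms~$\cA_\zeta$ of $\SFH(N)$ that depend linearly
on $\zeta \in H_1(N,\partial N)$ and preserve $\mathrm{Spin}^c$ structures. The
following is a sutured version of the doubling argument of~\cite{Zemke, DLVW}. We
include a proof because we also need it for cobordisms that are not homology
cobordisms.

\begin{lem} \label{lem:double}
Let~$W$ be a special cobordism built from a connected sutured manifold~$N$ using
only 1-handles and 2-handles. Let~$D$ be the cobordism from~$N$ to~$N$ obtained by
doubling~$W$ along its outgoing end.
\begin{enumerate}
\item \label{it:one} If~$W$ is a single 2-handle attached along~$\zeta$, then
$F_D = \cA_\zeta$.
\item \label{it:poly} In general, $F_D$ is a polynomial in the maps~$\cA_\zeta$.
\item \label{it:id} If $H_*(W,N;\FF_2) = 0$, then $F_D = \Id$.
\end{enumerate}
\end{lem}

\begin{proof}
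For~\eqref{it:one}, take a triple diagram $(\Sigma,\bolda,\boldb,\boldd)$
subordinate to~$\zeta$, with meridian~$\beta_1$ and framing curve~$\delta_1$.
If~$\boldb'$ is a small translate of~$\boldb$, then
$(\Sigma,\bolda,\boldd,\boldb')$ describes the dual handle. By associativity,
$F_D$ is the triangle map of $(\Sigma,\bolda,\boldb,\boldb')$ whose second input
is the product of the top generators $\Theta_{\beta,\delta}$ and
$\Theta_{\delta,\beta'}$. In the genus one summand containing~$\beta_1$
and~$\delta_1$, this product computes the map of $0$-surgery on the unknot, so it
gives the lower point of $\beta_1 \cap \beta_1'$. Thus the product is
$\cA_{\delta_1}(\Theta_{\beta,\beta'})$. Triangle maps commute on homology with
the action of a curve in~$\Sigma$, and $\Theta_{\beta,\beta'}$ induces the
identity. As~$\delta_1$ is isotopic to~$\zeta$, we get $F_D = \cA_\zeta$.

In general, suppose that there are~$p$ 1-handles, and that the 2-handles are
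attached along $\zeta_1,\dots,\zeta_k$. We can identify
\[
\SFH(N \mathbin{\#} p(S^1 \times S^2)) \cong \SFH(N) \otimes \Lambda^*\FF_2^p
\]
so that the 1-handle map is $x \mapsto x \otimes 1$, and the dual 3-handle map
takes the coefficient of the top exterior power. Then
\[
\cA_{\zeta_i} = \cA_{\zeta_i'} \otimes \Id + \Id \otimes (v_i \wedge \cdot\,)
\]
for some $\zeta_i' \in H_1(N,\partial N)$, where $v_i \in \FF_2^p$ records the
intersections of~$\zeta_i$ with the belt spheres. Each 2-handle and its dual are
attached in a neighbourhood of~$\zeta_i$. So, by~\eqref{it:one}, $F_D(x)$ is the
top coefficient of $\cA_{\zeta_1} \cdots \cA_{\zeta_k}(x \otimes 1)$. This
proves~\eqref{it:poly}. In case~\eqref{it:id}, we have $k = p$, and the top
coefficient is $\det(v_1,\dots,v_p)\,x = x$.
\end{proof}

% ----------------------------------------------------------------
\section{Sharp knots} \label{sec:sharp}

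We begin by justifying the examples given in the introduction.

\begin{lem} \label{lem:examples}
Alternating and quasi-alternating knots are totally sharp. Fibred knots and
homogeneous knots are sharp.
\end{lem}

\begin{proof}
For the first two classes, each $\HFKh(K,i)$ lies in a single Maslov
grading~\cite{OSalt, MO}. For a fibred knot, $\dim \HFKh(K,g) = |a_g| = 1$. A
homogeneous knot bounds an iterated Murasugi sum of the surfaces that Seifert's
algorithm produces from connected special alternating diagrams~\cite{Cromwell}.
For each summand, the dimension of the sutured Floer homology of the complement
is $|\det V| \neq 0$, where~$V$ is the Seifert matrix; see~\cite{OSalt}
and~\cite[Theorem~1.5]{decomp}. Both numbers are multiplicative under Murasugi
sum, the first by~\cite[Corollary~8.8]{decomp}, and the second because the
Seifert matrix of a sum is block triangular. Hence the sum has minimal genus, and
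the knot is sharp.
\end{proof}

\subsection{Pieces of the infinite cyclic cover}

Let~$K$ be a knot of genus $g \ge 1$, with exterior~$M$ and minimal genus Seifert
surface~$S$. Let~$\td M$ be the infinite cyclic cover, with deck
transformation~$t$. Choose a lift~$S^0$ of~$S$, and put $S^j = t^jS^0$. For
$a \le b$, we denote by $X[a,b]$ the part of~$\td M$ between~$S^a$ and~$S^b$. If
$a < b$, this is a taut sutured manifold with $R_- = S^a$ and $R_+ = S^b$. It is
also the $(b-a)$-fold cyclic cover of~$M$ cut along one lift of~$S$, so
Proposition~\ref{prop:cut} gives
\begin{equation} \label{eqn:power}
\dim \SFH(X[a,b]) = \bigl(\dim \HFKh(K,g)\bigr)^{b-a}.
\end{equation}

\begin{lem} \label{lem:window}
Let $X = X[a,b]$, where $a < b$.
\begin{enumerate}
\item \label{it:generated} We have $H_2(X) = 0$, and $H_1(X)$ is torsion-free and
generated by $H_1(R_-)$ and $H_1(R_+)$.
\item \label{it:lattice} If $a_g \neq 0$, then $H_1(X,R_\pm)$ has order
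$|a_g|^{b-a}$, and $H_1(X)$ embeds as a lattice in $H_1(\td M;\Q) \cong \Q^{2g}$.
\item \label{it:eigen} Suppose that $a_g \neq 0$, and that $x \in H_1(X)$
satisfies $t^m x = \lambda x$ in $H_1(\td M;\Q)$ for some integers $m \neq 0$
and~$\lambda$. Then~$x$ lies in $H_1(R_-)$ or in $H_1(R_+)$.
\end{enumerate}
\end{lem}

\begin{proof}
With coefficients in any field, $H_2(\td M) = 0$ as~$M$ is a homology circle with
a 2-dimensional spine. Also $H_3(\td M,X) = 0$, so $H_2(X) = 0$ over every field.
Hence $H_2(X;\Z) = 0$, the group $H_1(X)$ is torsion-free, and
$H_1(X,\partial X) \cong H^2(X) = 0$. This proves~\eqref{it:generated}.

The inclusions of~$S^0$ and~$S^1$ in $X[0,1]$ are given on~$H_1$ by a Seifert
matrix~$V$ and its transpose. As $|\det V| = |a_g|$, we
obtain~\eqref{it:lattice} by excision and induction.

For~\eqref{it:eigen}, we can assume that $a = 0$. We can also assume that
$m > 0$, after exchanging~$t$ with~$t^{-1}$ and~$R_-$ with~$R_+$. Let
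$\Lambda = H_1(S^0)$, and let $\theta = (1-t)^{-1}$, an automorphism of
$H_1(\td M;\Q)$. Since $V - V^T$ is unimodular,
\[
\Lambda \subseteq H_1(X[0,1]) = (1-t)\Lambda,
\]
so $\theta\Lambda \subseteq \Lambda$. The group $H_1(X)$ is the sum of the groups
$t^j(1-t)\Lambda$ for $0 \le j < b$. As $t\theta = \theta - 1$, we have
\[
\theta^b t^j(1-t) = (\theta-1)^j\theta^{b-1-j},
\]
and hence $\theta^b x \in \Lambda$. Applying~$\theta^m$ to $t^mx = \lambda x$
gives $(\theta-1)^m x = \lambda\theta^m x$. So $x = \theta\rho(\theta)x$ for some
integer polynomial~$\rho$, and $x = \rho(\theta)^b\theta^b x \in \Lambda$.
\end{proof}

\subsection{Torsion and the fundamental group}

Suppose that $a_g \neq 0$. Up to homotopy, $X = X[a,b]$ is obtained from~$S^a$ by
attaching equally many 1-cells and 2-cells. Let $T[a,b] \in \Z[H_1(X)]$ be the
determinant of the boundary map of $C_*(X,S^a;\Z[H_1(X)])$. In the group ring of
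$H_1(\td M;\Q)$, on which~$t$ acts as a ring automorphism,
\begin{equation} \label{eqn:T}
T[a,c] \doteq T[a,b]\,T[b,c] \quad \text{and} \quad T[a+1,b+1] \doteq t(T[a,b]).
\end{equation}
Friedl, Juh\'asz, and Rasmussen~\cite{FJR} proved that $T[a,b]$ is the graded
Euler characteristic of $\SFH(X)$, up to a unit. The computation that starts the
next proof is also theirs.

\begin{prop} \label{prop:sharp}
Suppose that~$K$ is sharp, and let $X = X[a,b]$, where $a < b$.
\begin{enumerate}
\item \label{it:PT} We have $P(X) \doteq T[a,b]$.
\item \label{it:transversal} No two distinct points of the support of $T[a,b]$
differ by an element of $H_1(R_-)$ or of $H_1(R_+)$.
\item \label{it:free} The commutator subgroup of $\pi_1(X)$ is free.
\end{enumerate}
\end{prop}

\begin{proof}
Write $T = T[a,b]$ and $H_\pm = H_1(X,R_\pm)$. If~$\chi$ is a non-trivial
character of~$H_-$, then $H_0(R_-;\Cx_\chi) \neq 0$ and $H_0(X;\Cx_\chi) = 0$. So
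$H_1(X,R_-;\Cx_\chi) \neq 0$, which means that $\chi(T) = 0$. If~$\chi$ is a
non-trivial character of~$H_+$, then similarly
$H_1(X,R_+;\Cx_{\bar\chi}) \neq 0$, and $\chi(T) = 0$ by Poincar\'e duality. The
trivial character takes~$T$ to $\pm|H_-|$, and $|H_-| = |H_+|$. It follows that,
up to sign, the image of~$T$ in each of $\Z[H_-]$ and $\Z[H_+]$ is the sum of all
the group elements.

By sharpness and Equation~\eqref{eqn:power}, we have $\dim \SFH(X) = |H_\pm|$.
Hence each coset of $H_1(R_\pm)$ supports exactly one generator of $\SFH(X)$, and
all the generators contribute to~$T$ with the same sign. This
proves~\eqref{it:PT} and~\eqref{it:transversal}.

For~\eqref{it:free}, consider the summand of $\SFH(X;\Z)$ at a vertex of the
convex hull of its support. By the above, it has rank at most one. As~$X$ is taut
and $H_2(X) = 0$, this summand is the sutured Floer homology of a taut sutured
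manifold~\cite[Corollary~4.15]{polytope}. A taut sutured manifold that is not a
product has sutured Floer homology of rank at least
two~\cite[Theorem~9.7]{decomp}, so the summand is~$\Z$. By a theorem of
Altman~\cite[Theorem~A]{Altman}, a strongly balanced sutured manifold with
$H_2 = 0$ and with~$\Z$ at a vertex has a taut depth one foliation whose only
compact leaves are the components of~$R_\pm$. This applies as $\partial X$ is
connected. The remaining leaves are non-compact, and are the fibres of a
fibration of $X \setminus (R_- \cup R_+)$ over~$S^1$. So $\pi_1(X)$ has a free
normal subgroup with quotient~$\Z$.
\end{proof}

% ----------------------------------------------------------------
\section{Concordance maps are local in cyclic covers} \label{sec:local}

\subsection{Notation} \label{sec:notation}

From now on, $\CC$ is a ribbon or invertible decorated concordance from~$K_0$
to~$K_1$. The objects that Section~\ref{sec:sharp} attaches to~$K_i$ carry the
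subscript~$i$. By~\cite[Section~5.3]{JM}, the decoration makes the exterior~$W$ a
special cobordism from~$M_0$ to~$M_1$, and $F_W = F_\CC$. We define a special
cobordism
\[
U = W \cup (M_1 \times I) \cup W'
\]
from~$M_0$ to itself, and a map $q \colon U \to Z$, as follows.
\begin{itemize}
\item In the ribbon case, $W'$ is the mirror image of~$W$, so that~$U$ is the
double. We let $Z = W$, and~$q$ is the folding map.
\item In the invertible case, $W'$ is the exterior of the inverse, decorated so
that~$U$ is the product $M_0 \times I$, as in the proof
of~\cite[Theorem~1.6]{JM}. We let $Z = M_0$, and~$q$ is the projection.
\end{itemize}
In both cases, $H_*(Z,M_0) = 0$, and up to homotopy~$Z$ is obtained from~$M_0$ by
attaching equally many 1-cells and 2-cells. Furthermore, the map
$\pi_1(M_1) \to \pi_1(Z)$ is onto. In the invertible case, this is because
$q|_{M_1}$ has degree one.

A tilde denotes the infinite cyclic cover, and a subscript~$n$ the $n$-fold
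cyclic cover. Let $f \in \Z[t^{\pm 1}]$ be the determinant of the boundary map of
$C_*(\td Z,\td M_0)$; then $f(1) = \pm 1$. We put
\[
A = H_1(\td Z;\Q),
\]
and use~$q$ to grade by~$A$ the sutured Floer homology of every sutured manifold
contained in~$\td U$. The goal of this section is the following result, in which
neither knot needs to be sharp.

\begin{thm} \label{thm:divide}
Suppose that~$f$ is a unit, that $g(K_0) = g(K_1) = g \ge 1$, and that
$\HFKh(K_0,g)$ and $\HFKh(K_1,g)$ have the same dimension~$r$. If~$c$ is large
enough, and~$n$ is large enough in terms of~$c$, then
\[
P(X_1[c,n-c]) \ \text{ divides } \ P(X_0[0,n]) \ \text{ in } \Z[A].
\]
\end{thm}

\begin{idea}
We split~$U_n$ along two hypersurfaces~$N^-$ and~$N^+$ that agree with the cover
of~$M_0$ near one lift of~$S_0$, and with the cover of~$M_1$ along $X_1[c,n-c]$.
The map from $\Top(N^-)$ to $\Top(N^+)$ has rank at least~$r^n$, since the map
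of~$U_n$ factors through it. It has rank at most~$r^n$, since it factors through
the cover of~$M_1$. So its image is a copy of $\SFH(X_0[0,n])$. On the other
hand, this map is the identity on the tensor factor $\SFH(X_1[c,n-c])$.
\end{idea}

\subsection{Truncating the cobordism}

Write~$W$ as a collar $M_0 \times I$ with handles of index 1, 2, and~3 attached
in this order, those of the same index being disjoint. Do the same for~$W'$,
starting from its outgoing end. In the ribbon case, we use no 3-handles, and the
handles of~$W'$ are the mirror images of those of~$W$. In the invertible case, we
arrange that the product structure of~$U$ extends the two collars. Each 3-handle
meets the adjacent copy of~$M_1$ in two balls. Join each such ball
to~$\partial M_1$ by an arc in~$M_1$ that avoids the other balls.

Choose a continuous function $h \colon \td U \to \RR$ with $h \circ t = h+1$.
Let~$d$ exceed the oscillation of~$h$ on each lift of each handle and of each of
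the above arcs. Choose $b > 0$ such that, on both ends of~$\td U$, we have
$h < b$ on and below~$S_0^0$, and $h > -b$ on and above it. In the invertible
case, we also require that $|h| < b$ on $S_0^0 \times I$. If~$c$ is large enough,
then, for every $n > 2c$, the manifold
\[
X = X_1[c,n-c]
\]
satisfies $h(X \times I) \subseteq [b+7d,\, n-b-7d]$.

Say that a lifted handle of index~$p$ is \emph{selected} if~$h$ maps it into
\[
[b+2pd,\, n-b-2pd].
\]
A handle of lower index that meets a selected handle is also selected. So the
collar of~$W_n$, together with the selected handles of~$W$, is a cobordism~$W^-$
from $M_{0,n}$ to some manifold~$N^-$. The selected handles of~$W'$ similarly give
a cobordism~$W^+$ from a manifold~$N^+$ to $M_{0,n}$.

The manifolds~$N^\pm$ are connected. Indeed, only the 3-handles could disconnect
them. The two arcs belonging to a selected 3-handle meet only selected handles,
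so they lie in~$N^\pm$ and join both sides of the handle to the boundary torus.
We obtain a factorization of~$U_n$ into special cobordisms
\[
M_{0,n} \xrightarrow{\ W^-\ } N^- \xrightarrow{\ B\ } N^+ \xrightarrow{\ W^+\ } M_{0,n},
\]
where~$B$ consists of $M_{1,n} \times I$ and the remaining handles.

No selected handle meets~$S_0^0$, and every handle that meets~$X$ is selected.
Hence~$N^\pm$ contains disjoint copies of~$S_0^0$ and of~$X$. Cutting~$N^\pm$
along~$S_0^0$ gives a sutured manifold~$Y^\pm$, which we view in~$\td U$, with
$R_- = S_0^0$ and $R_+ = S_0^n$. Let~$E^\pm$ be the closure of
$Y^\pm \setminus X$. For large~$n$, the set $Y^\pm \cap h^{-1}(n/2)$ lies in~$X$,
away from~$S_1^c$ and~$S_1^{n-c}$. So~$E^\pm$ has two components, one
between~$S_0^0$ and~$S_1^c$, and the other between~$S_1^{n-c}$ and~$S_0^n$. In
particular, the genus~$g$ surfaces $S_0^0$, $S_1^c$, and~$S_1^{n-c}$ are
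homologous, and form a system in~$N^\pm$. Proposition~\ref{prop:cut} gives
isomorphisms
\begin{equation} \label{eqn:split}
\SFH(E^\pm) \otimes \SFH(X) \longrightarrow \SFH(Y^\pm) \longrightarrow \Top(N^\pm),
\end{equation}
the first of which is homogeneous for the $A$-grading. We denote their
composition by~$G^\pm$.

\subsection{The middle cobordism}

\begin{lem} \label{lem:middle}
There is a homogeneous map $\varepsilon \colon \SFH(E^-) \to \SFH(E^+)$ such that
\[
F_B \circ G^- = G^+ \circ (\varepsilon \otimes \Id_{\SFH(X)}).
\]
\end{lem}

\begin{proof}
In the invertible case, $B$ contains a product $S_0^0 \times I$ coming from the
product structure of~$U$, and the product $X \times I \subset M_{1,n} \times I$.
These are disjoint, as one sees from the values of~$h$. Their complement in~$B$
is a special cobordism from~$E^-$ to~$E^+$ that lifts to~$\td U$.
Let~$\varepsilon$ be its map, which is homogeneous by Lemma~\ref{lem:homog}. A
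handle decomposition of this complement gives one of~$B$ in which all the handles
are attached inside~$E^-$. The formula now follows by applying
Proposition~\ref{prop:cut}\eqref{it:commute} to both maps in~\eqref{eqn:split}.

In the ribbon case, $N^+ = N^-$, and~$B$ is the double of the cobordism
from~$N^-$ to~$M_{1,n}$ formed by the remaining 1-handles and 2-handles. By
Lemma~\ref{lem:double}\eqref{it:poly}, the map~$F_B$ is a polynomial in
the~$\cA_\zeta$ for $\zeta \in H_1(N^-,\partial N^-)$. The group $H_1(N^-)$ is
generated by $H_1(E^-)$, $H_1(X)$, and a meridian in~$\partial N^-$. By
Lemma~\ref{lem:window}\eqref{it:generated}, the image of $H_1(X)$ lies in that of
$H_1(E^-)$. Hence we can take every~$\zeta$ to be a knot in~$E^-$.

For such a knot, $\cA_\zeta$ is the map of a special cobordism whose handles are
attached inside~$E^-$, by Lemma~\ref{lem:double}\eqref{it:one}. So
Proposition~\ref{prop:cut}\eqref{it:commute} gives
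$\cA_\zeta \circ G^- = G^- \circ (\cA_\zeta \otimes \Id)$. We let~$\varepsilon$ be
the same polynomial in the endomorphisms~$\cA_\zeta$ of $\SFH(E^-)$. It preserves
$\mathrm{Spin}^c$ structures, and is therefore homogeneous.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:divide}}

By Equation~\eqref{eqn:power}, both $\Top(M_{0,n})$ and $\Top(M_{1,n})$ have
dimension~$r^n$. Consider
\[
L = F_B(\Top(N^-)) \subseteq \Top(N^+).
\]
The cobordism~$B$ is a composition $N^- \to M_{1,n} \to N^+$, and the handles of
both factors avoid~$S_1^c$. By Proposition~\ref{prop:cut}, the restriction
of~$F_B$ to $\Top(N^-)$ factors through $\Top(M_{1,n})$. Hence $\dim L \le r^n$.

Next, $F_{U_n} = \Id$. This is clear in the invertible case. In the ribbon case,
we have $H_*(W_n,M_{0,n}) = 0$ because~$f$ is a unit, so
Lemma~\ref{lem:double}\eqref{it:id} applies. The handles of~$W^\pm$
avoid~$S_0^0$, so the maps $F_{W^\pm}$ preserve the subspaces~$\Top$. It follows
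that $F_{W^+}(L) = \Top(M_{0,n})$. Comparing dimensions, we see that
\[
F_{W^+} \colon L \to \Top(M_{0,n})
\]
is an isomorphism.

Now cut along~$S_0^0$. By Proposition~\ref{prop:cut}\eqref{it:commute}, the
restriction of~$F_{W^+}$ to $\Top(N^+)$ becomes the map of a special cobordism
from~$Y^+$ to $X_0[0,n]$ that lies in~$\td U$. This map is homogeneous by
Lemma~\ref{lem:homog}. By Lemma~\ref{lem:middle}, we have
$L = G^+(\im \varepsilon \otimes \SFH(X))$, and $\im \varepsilon$ is a graded
subspace of $\SFH(E^+)$. So we have a homogeneous isomorphism
\[
\im \varepsilon \otimes \SFH(X) \cong \SFH(X_0[0,n]).
\]
Taking graded dimensions proves the theorem. \qed

% ----------------------------------------------------------------
\section{Genus-preserving concordances preserve twisted homology} \label{sec:twisted}

Throughout this section, $K_1$ is sharp and $g(K_0) = g(K_1) = g \ge 1$.

\begin{lem} \label{lem:setup}
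The knot~$K_0$ is sharp, and both maps $H_1(\td M_i;\Q) \to A$ are isomorphisms.
If~$c$ is large enough, and~$n$ is large enough in terms of~$c$, then
\begin{equation} \label{eqn:divide}
T_1[c,n-c] \ \text{ divides } \ T_0[0,n].
\end{equation}
\end{lem}

\begin{proof}
The map~$F_\CC$ embeds $\HFKh(K_0,g)$ in $\HFKh(K_1,g)$ and preserves the Maslov
grading, so~$K_0$ is sharp. Hence $H_1(\td M_i;\Q)$ has dimension~$2g$ for
$i \in \{0,1\}$. Its map to~$A$ is injective for $i = 0$, since $f \neq 0$, and
is onto for $i = 1$. So both maps are isomorphisms.

It follows that~$f$ is a unit of $\Q[t^{\pm 1}]$. As $f(1) = \pm 1$, it is a unit
of $\Z[t^{\pm 1}]$. It also follows that $\Delta_{K_0}$ and $\Delta_{K_1}$ are
proportional, and hence equal. By sharpness, the groups $\HFKh(K_i,g)$ have the
same dimension. Now~\eqref{eqn:divide} is a consequence of
Theorem~\ref{thm:divide} and Proposition~\ref{prop:sharp}\eqref{it:PT}.
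\end{proof}

\subsection{Modules and orders}

Let $R = \Q[A]$ be the group ring of the additive group~$A$. It is the directed
union of the Laurent polynomial rings~$\Q[A']$ over the lattices $A' \subset A$,
and is free over each of them. Every map of finitely presented $R$-modules is
induced from one of these subrings. Consequently, $R$ is a domain with greatest
common divisors, and finitely generated submodules of finitely presented modules
are finitely presented. Furthermore, a finitely presented torsion module~$Q$ has
an \emph{order} $\ord Q \in R$, the greatest common divisor of the maximal minors
of a presentation matrix, and the order is multiplicative in short exact
sequences.

The homomorphism $\pi_1(\td Z) \to A$ defines a local system with fibre~$R$. Let
$\mu$ be a meridian that meets~$S_0$ and~$S_1$ once, and let $\ell \subset \td U$
be the preimage of the vertical annulus $\mu \times I$. This is contractible. We
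put
\[
\cM = H_1(\td Z,q(\ell);R), \qquad \cM_i = H_1(\td M_i,\td M_i \cap \ell;R),
\]
and define $\cM_i[a,b]$ in the same way using $X_i[a,b]$. The deck
transformation acts on~$\cM$ and~$\cM_i$ semilinearly, meaning that
$t(yz) = t(y)\,t(z)$ for $y \in R$.

\begin{lem} \label{lem:modules}
Let $a \le b \le b'$ and $i \in \{0,1\}$.
\begin{enumerate}
\item \label{it:sub} The finitely presented module $\cM_i[a,b]$ embeds
in~$\cM_i$. For $a < b$, it is the sum of the modules $t^j\cM_i[0,1]$ with
$a \le j < b$.
\item \label{it:order} The module $\cM_i[a,a]$ is free of rank~$2g$. The quotient
$\cM_i[a,b']/\cM_i[a,b]$ has a square presentation matrix of determinant
$T_i[b,b'] \neq 0$.
\item \label{it:maps} The map $\cM_0 \to \cM$ is injective, the map
$p \colon \cM_1 \to \cM$ is onto with torsion kernel, and $H_2(\td Z;R) = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the commutative case of an observation of Strebel~\cite{Strebel}: A map of
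free $R$-modules is injective if it becomes injective under the augmentation
$R \to \Q$. Indeed, any finite set of its columns then has a non-zero maximal
minor. So, for a 2-dimensional CW pair, the vanishing of~$H_2$ over~$\Q$ implies
its vanishing over~$R$. This applies to the pairs
\[
(X_i[b,b'],S_i^b), \quad (X_i[b,b'],S_i^{b'}), \quad (\td Z,\td M_0), \quad
\text{and} \quad (\td Z,\emptyset).
\]
Parts~\eqref{it:sub} and~\eqref{it:order} now follow from the exact sequences of
triples and the Mayer--Vietoris sequence, as~$S_i$ is homotopy equivalent to a
wedge of~$2g$ circles. We also get the first and last claims
of~\eqref{it:maps}. The map~$p$ is onto because $\pi_1(\td M_1) \to \pi_1(\td Z)$
is. Its kernel is torsion because~$\cM_1$ has rank~$2g$, while~$\cM$ contains
$\cM_0[0,0] \cong R^{2g}$.
\end{proof}

\subsection{Newton polytopes}

The \emph{Newton polytope} of a non-zero $y \in R$ is the convex hull of its
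support. By an \emph{edge} of~$y$, we mean a one-dimensional face of this
polytope. Thus~$y$ has an edge unless it is a unit. The Newton polytope of a
product is the Minkowski sum of those of the factors. So the directions of the
edges of a product are exactly the directions of the edges of the factors.

\begin{lem} \label{lem:Newton}
Let $\delta$, $e$, and~$e'$ be non-zero elements of~$R$ such that~$\delta$
divides $t^{-j}(e)\,t^j(e')$ for all large~$j$. If an edge of~$\delta$ is parallel
to $x \in A \setminus \{0\}$, then $t^m x = \lambda x$ for some integers
$m \neq 0$ and~$\lambda$.
\end{lem}

\begin{proof}
For each large~$j$, either $t^jx$ is parallel to an edge of~$e$, or $t^{-j}x$ is
parallel to an edge of~$e'$. There are only finitely many edges, so
$t^mx = \lambda x$ for some $m > 0$ and some non-zero rational number
$\lambda = u/v$, written in lowest terms. If $|v| = 1$, we are done, and if
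$|u| = 1$, we replace~$m$ by~$-m$. So suppose that $|u|$, $|v| \ge 2$.

Choose a $\Q$-linear map $\xi \colon A \to \RR$ with kernel~$\Q x$ whose maximum
on the Newton polytope of~$\delta$ is attained along the given edge. For a
non-zero $y \in R$, the terms of~$y$ on which~$\xi$ is largest lie on a line
$x_0 + \Q x$. If~$c_s$ is the coefficient of $x_0 + sx$ in~$y$, let
\[
\widehat{y}(w) = \sum_{s \in \Q} c_s \exp(sw), \qquad w \in \Cx.
\]
Up to factors $\exp(sw)$, this function is well defined and multiplicative
in~$y$. For $j = mk$, the map~$t^j$ acts on~$\Q x$ by~$\lambda^k$. So the
functions associated to $t^{-j}(e)$ and $t^j(e')$ have the form
$\varphi(\lambda^{-k}w)$ and $\varphi'(\lambda^kw)$. Here~$\varphi$ and~$\varphi'$
come from the parts of~$e$ and~$e'$ supported on lines parallel to~$x$, so they
range over a finite set of non-zero functions that does not depend on~$k$.

After dividing~$x$ by an integer, we can assume that~$\widehat\delta$ and all
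these functions are Laurent polynomials in~$\exp(w)$. Then there is a
constant~$C$ such that each of their zero sets is a union of at most~$C$ cosets
of~$2\pi i\Z$. As~$\widehat\delta$ has at least two terms, it vanishes on some
coset $w_0 + 2\pi i\Z$. For large~$k$, the product
$\varphi(\lambda^{-k}w)\varphi'(\lambda^kw)$ must then vanish on this coset.
However,
\[
\Z \cap \lambda^k\Z = u^k\Z \quad \text{and} \quad \Z \cap \lambda^{-k}\Z = v^k\Z.
\]
So the two factors vanish on subsets of the coset of density at most $C|u|^{-k}$
and $C|v|^{-k}$, respectively. This is a contradiction for large~$k$.
\end{proof}

\subsection{Vanishing of the kernel}

\begin{prop} \label{prop:injective}
The map $p \colon \cM_1 \to \cM$ is injective.
\end{prop}

\begin{proof}
We regard~$\cM_0$ as a submodule of~$\cM$. Suppose that $z \in \ker p$ is
non-zero. Choose~$c$ large enough for Lemma~\ref{lem:setup}, and such that
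\[
z \in \cM_1[-c,c] \quad \text{and} \quad \cM_0[0,1] \subseteq p(\cM_1[-c,c]).
\]
Let $e' = T_1[-c,c]$. Since~$z$ is torsion and $\cM_1[-c,-c]$ is free, $Rz$
embeds in the quotient $\cM_1[-c,c]/\cM_1[-c,-c]$. This is the cokernel of a
square matrix~$D$ of determinant~$e'$. If the vector~$v$ represents~$z$, then the
annihilator of~$z$ is generated by the least common denominator~$\delta$ of the
entries of~$D^{-1}v$. Thus
\[
Rz \cong R/(\delta),
\]
where~$\delta$ divides~$e'$ and is not a unit.

Choose a submodule $F \subseteq \cM_1[-c,c]$ that~$p$ maps isomorphically onto
the free module $\cM_0[0,0]$. Then $\cM_1[-c,c]/F$ is torsion; let~$e$ be its
order. For large~$j$, put $n = 2j$ and $Q = \cM_1[-c,n+c]$. By
Lemma~\ref{lem:modules},
\[
\ord(Q/F) \doteq e\,T_1[c,n+c], \qquad \cM_0[0,n] \subseteq p(Q), \qquad t^jz \in Q.
\]
So there is a finitely generated submodule $Q' \subseteq Q$, containing~$F$
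and~$t^jz$, such that $p(Q') = \cM_0[0,n]$. The kernel of the surjection
\[
Q'/F \longrightarrow \cM_0[0,n]/\cM_0[0,0]
\]
contains a copy of $R\,t^jz \cong R/(t^j(\delta))$, because~$F$ is torsion-free.
Comparing orders, we see that
\[
t^j(\delta)\,T_0[0,n] \ \text{ divides } \ e\,T_1[c,n+c].
\]
By~\eqref{eqn:divide} and~\eqref{eqn:T}, it follows that $t^j(\delta)$ divides
$e\,T_1[n-c,n+c] \doteq e\,t^{2j}(e')$. In other words, $\delta$ divides
$t^{-j}(e)\,t^j(e')$ for all large~$j$.

Choose an edge of~$\delta$. As~$\delta$ divides~$e'$, there is a parallel edge of
$e' = T_1[-c,c]$. Its endpoints are distinct points of the support, and they
differ by some $x \in H_1(X_1[-c,c])$. By Lemma~\ref{lem:Newton} and
Lemma~\ref{lem:window}\eqref{it:eigen}, the class~$x$ lies in $H_1(R_-)$ or in
$H_1(R_+)$. This contradicts
Proposition~\ref{prop:sharp}\eqref{it:transversal}.
\end{proof}

% ----------------------------------------------------------------
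\section{Genus-preserving concordances preserve the knot type} \label{sec:type}

\subsection{The fundamental group}

We use the following theorem of Stallings~\cite[Section~7]{Stallings}: If~$J$ is
a group with $H_2(J;\Q) = 0$, then any family of elements of~$J$ that is linearly
independent in $H_1(J;\Q)$ is a basis of a free subgroup.

\begin{prop} \label{prop:pi1}
If~$K_1$ is sharp and $g(K_0) = g(K_1) \ge 1$, then $\pi_1(M_1) \to \pi_1(Z)$ is
an isomorphism.
\end{prop}

\begin{proof}
We already know that this map is onto. A loop in its kernel lifts to~$\td M_1$,
and so lies in some $X = X_1[a,b]$. Hence it suffices to show that
$\pi_1(X) \to \pi_1(\td Z)$ is injective. Let~$H$ and~$J$ be the kernels of the
maps from $\pi_1(X)$ and $\pi_1(\td Z)$ to~$A$, respectively. It is enough to
prove that $H \to J$ is injective.

As $H_1(X)$ embeds in~$A$, the group~$H$ is the commutator subgroup of
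$\pi_1(X)$. It is free by Proposition~\ref{prop:sharp}\eqref{it:free}. The
rational homology groups of the covers corresponding to~$H$ and~$J$ are direct
summands of $H_*(X;R)$ and $H_*(\td Z;R)$, compatibly with the map between them.
So $H_2(J;\Q) = 0$ by Lemma~\ref{lem:modules}\eqref{it:maps}. Furthermore, each
of the maps
\[
H_1(H;\Q) \to H_1(X;R) \to \cM_1[a,b] \to \cM_1 \to \cM
\]
is injective, the last one by Proposition~\ref{prop:injective}. Their composition
factors through $H_1(J;\Q)$. Hence the image of a free basis of~$H$ is linearly
independent in $H_1(J;\Q)$, and $H \to J$ is injective by Stallings' theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Since~$F_\CC$ is an injection of finite dimensional vector spaces,
\eqref{it:equal} implies~\eqref{it:iso}. The implications
\eqref{it:iso}$\Rightarrow$\eqref{it:nonzero}$\Rightarrow$\eqref{it:genus} follow
from genus detection and~\eqref{eqn:weak}.

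Now assume~\eqref{it:genus}. If $g = 0$, both knots are trivial. Otherwise, we use
Proposition~\ref{prop:pi1} to produce a map between~$M_0$ and~$M_1$ that is an
isomorphism on~$\pi_1$, and that restricts to the identification of the boundary
tori given by~$\CC$.

In the invertible case, $q|_{M_1}$ is such a map. In the ribbon case, we argue as
in~\cite[Lemma~3.2]{Gordon}. Since~$M_1$ is aspherical and
$\pi_1(M_1) \to \pi_1(W)$ is an isomorphism, there is a retraction $W \to M_1$
that is the projection on the vertical boundary. Its restriction to~$M_0$ has
degree one, so it is onto on~$\pi_1$. It is also injective on~$\pi_1$, because
$\pi_1(M_0) \to \pi_1(W)$ is injective for every ribbon homology cobordism;
see~\cite[Lemma~3.1]{Gordon} and~\cite[Section~1.1]{DLVW}.

The exteriors of non-trivial knots are irreducible and have incompressible
boundary. So, by Waldhausen's theorem~\cite[Theorem~6.1]{Waldhausen}, our map is
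homotopic to a homeomorphism relative to the boundary. It preserves the oriented
meridian and longitude, and hence extends to an orientation-preserving
homeomorphism of~$S^3$ that takes one oriented knot to the other. Therefore
$K_0 = K_1$. \qed

% ----------------------------------------------------------------
\end{document}
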